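\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Si}{\Sigma}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\e}{\epsilon}
\newcommand{\pd}{\partial}
\newcommand{\ms}{\mathbf{M}}
\newcommand{\mina}{\min\ms}
\newcommand{\Gap}{\operatorname{Gap}}
\newcommand{\Tilt}{\operatorname{Tilt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\SO}{\mathrm{SO}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title[Metrics with no calibrated cycles]{Open sets of metrics in which no integral cycle can be calibrated: polynomial Lavrentiev gap}
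\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Liu proved that, in codimension at least two, every non-zero integral homology class has no calibrated representative for an open set of metrics. The metrics he constructs do calibrate a multiple of the class. We show that calibration can fail for all multiples of all classes at once, and that this failure survives perturbation.

Let $d\ge3$ and $c\ge4$. Every closed oriented manifold $M^{d+c}$ carries a non-empty open set of metrics in which no non-zero $d$-dimensional integral cycle is calibrated. In these metrics the mass-minimizer in each real homology class is unique and has no rectifiable part. Moreover, the integral minimal mass of a class exceeds its real minimal mass $k$ by at least a constant times $k^{1-2/(c-1)}$. Thus Burago's bounded distance theorem has no analogue for these cycles.

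In the other direction, we prove that in every smooth metric the difference is $O(k^{1-2/(3c+2)})$. This gives a power rate in Federer's 1974 limit theorem for the minimal masses of multiples. The best possible rate is thereby determined up to a factor of at most $4$ in the exponent.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Our surfaces are the integral currents of Federer and Fleming \cite{FF}, and $M$ is a closed connected oriented smooth manifold of dimension $n=d+c$. Given a metric $g$, a class $[\Si]\in H_d(M,\Z)$ has a least mass $\mina^g_\Z([\Si])$ among integral cycles and a least mass $\mina_\R^g([\Si])$ among real cycles.

The main tool for proving that a cycle minimizes area is a calibration \cite{HL}. Federer \cite{HF2} showed that the minimizers in $[\Si]$ are calibrated by a flat cochain (a weakly closed measurable form) exactly when the \emph{Lavrentiev gap}
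\[
\Gap_g([\Si])=\mina^g_\Z([\Si])-\mina^g_\R([\Si])
\]
is zero. He proved that this always happens when $c=1$, and that in general
\begin{equation}\label{fed}
\Gap_g(k[\Si])=o(k)\qquad\text{as }k\to\infty.
\end{equation}

For $c\ge2$ and $[\Si]\neq0$, Liu \cite{L1,L2} found open sets of metrics with $\Gap_g([\Si])>0$. For a non-torsion class, his method is to calibrate a connected submanifold representing a multiple of $[\Si]$. In his construction the real minimizer is therefore still a submanifold, with a fractional multiplicity. This leaves a more basic question.

\textbf{In a generic metric, is some multiple of each class calibrated? Is any cycle calibrated at all?}

Lawson \cite{La} studied classes with a calibrated multiple on flat tori, under the name of stable classes. Special metrics with unstable classes are known. For instance, Mumford's ruled surface \cite[I.10]{Ha} has a class that contains a positive closed current, although no multiple of it is effective. One might expect such examples to disappear under perturbation. For $d=1$ this is the spirit of Ma\~n\'e's conjecture \cite{Ma}, that generic minimizing measures are carried by periodic orbits. Our main theorem answers both questions in the negative.

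\begin{thm}\label{main}
Assume that $d\ge3$ and $c\ge4$. There is a non-empty open set $\Omega$ of smooth metrics on $M$ such that, for every $g\in\Omega$,
\begin{itemize}
\item no non-zero $d$-dimensional integral cycle is calibrated by a flat cochain;
\item each class in $H_d(M,\R)$ contains exactly one mass-minimizing real cycle, and its mass measure vanishes on all $d$-rectifiable sets;
\item there is $\ka>0$ such that all non-zero $[\Si]\in H_d(M,\Z)$ satisfy
\[
\Gap_g([\Si])\ge\ka\big(1+\mina_\R^g([\Si])\big)^{1-\frac2{c-1}}.
\]
\end{itemize}
\end{thm}
\begin{rem}
The set $\Omega$ is open in $C^J$ for a finite $J=J(n)$. For $g\in\Omega$ the real minimizers are the linear combinations of $b_d(M)$ currents. Each of these is the average of the leaves of a foliation of an immersed hypersurface, and every leaf is dense in that hypersurface.
\end{rem}
\begin{rem}
By \eqref{fed}, for $g\in\Omega$ every non-zero area-minimizing $d$-cycle has a multiple that is not area-minimizing.
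\end{rem}

Much of the theorem holds in two borderline cases.
\begin{thm}\label{border}
\leavevmode
\begin{itemize}
\item Let $d\ge3$ and $c=3$, and let $[\Si]$ be a non-torsion class. On a non-empty open set of metrics, the conclusions of Theorem \ref{main} hold for all cycles and classes whose real homology class lies in $\R[\Si]$.
\item Let $d=2$ and $c\ge3$. The conclusions of Theorem \ref{main} hold for at least one smooth metric.
\end{itemize}
\end{thm}

For $d=1$, Burago's bounded distance theorem \cite{Bu} (see also \cite{CS}) implies that $\Gap_g$ is bounded. For $c=1$ it vanishes. The theorems above show that in between it can grow like a power, which raises a second question.

\textbf{How fast is the convergence in Federer's theorem \eqref{fed}?}

\begin{thm}\label{upper}
Let $d\ge1$ and $c\ge2$. For every smooth metric $g$ on $M$ there is $C$ such that all $[\Si]\in H_d(M,\Z)$ satisfy
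\[
\Gap_g([\Si])\le C\big(1+\mina^g_\R([\Si])\big)^{1-\frac{2}{3c+2}}.
\]
\end{thm}
\begin{thm}\label{prod}
Let $d,c\ge2$. There are a closed oriented $d$-manifold $N$, a smooth metric $g$ on $N\times S^c$ and $\ka>0$ with
\[
\Gap_g(k[N\times\mathrm{point}])\ge\ka\,k^{1-\frac2c}\qquad\text{for all }k\ge1.
\]
If $d\ge3$, the metrics with this property contain a non-empty open set.
\end{thm}
\begin{rem}
For $d,c\ge2$, the best exponent $\theta$ in a universal estimate $\Gap_g(k[\Si])=O(k^{1-\theta})$ thus lies between $\frac2{3c+2}$ and $\frac2c$. We do not determine its exact value. We also leave open whether open sets as in Theorem \ref{main} exist when $d=2$, or on arbitrary manifolds when $c=2$.
\end{rem}

\subsection{Sketch of proof}
We represent a multiple of each class in a basis of homology by an immersed manifold $N$, whose normal bundle is flat with dense holonomy $\Ga\to \SO(c)$. As in Mumford's example, the normal sphere bundle $X$ is foliated by dense leaves, and their average is a real cycle homologous to $N$. We build a metric in which these leaves are the only calibrated objects. Constructions of this type for compact submanifolds are due to Zhang \cite{Zh}. Calibrations of foliations go back to Rummler, Sullivan and Harvey--Lawson \cite{Ru,Su,HL2}.

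The main point is that the foliation and its calibration both persist when the metric is perturbed. Diophantine minimal foliations of tori persist by work of Moser \cite{Mo} and, in higher codimension, Nguyen \cite{Ng}. As Nguyen observes, minimal foliations of higher codimension need not be calibrated. We replace the Diophantine condition by two properties of an arithmetic group $\Ga$. A spectral gap makes the leafwise Jacobi operator invertible, so the foliation persists. The vanishing of first cohomology, read through Poincar\'e duality on $N$, lets us solve for the new calibration. Vanishing of this kind is familiar from local rigidity of isometric actions \cite{Fi}.

An integral cycle of mass $k$ meets a typical fibre in $O(k)$ points. If it is almost calibrated, these points are almost permuted by $\Ga$. The spectral gap forces an average displacement of order $k^{-1/(c-1)}$, and the excess area is quadratic in the displacement.

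For Theorem \ref{upper}, we write a mollified real minimizer as an average of small discs. We then sample discs at random and fill in their boundary.

\section{Basic Notations}
The letters $C$ and $\ka$ denote large and small positive constants, which may change from line to line.

\subsection{Currents and calibrations}
We follow \cite{HF,HF2}. Let $\Gr$ be the bundle of oriented $d$-planes over $M$, with a fixed auxiliary Riemannian distance. Planes are identified with simple $d$-vectors up to positive scaling. Mass is dual to comass, so a current $T$ of finite mass can be written as
\begin{equation}\label{var}
T(\beta)=\int_{\Gr}\frac{\beta(\xi)}{|\xi|_g}\,dV(\xi),\qquad V\ge0,\quad V(\Gr)=\ms(T).
\end{equation}
If a cycle is calibrated by a flat cochain, its mass equals the real minimal mass of its class.

\begin{defn}
Let $Z\subset\Gr$ be compact. A closed $d$-form $\Phi$ of class $C^2$ is \emph{sharp along $Z$} in the metric $g$ if the function
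\[
G(\xi)=1-\Phi(\xi)/|\xi|_g
\]
vanishes on $Z$ and satisfies $G\ge\ka\dist(\cdot,Z)^2$ on $\Gr$.
\end{defn}
Such a form is a calibration, and it calibrates exactly the planes in $Z$.

\subsection{Flat bundles}
Let $\pi:E\to N$ be a flat $\SO(c)$ vector bundle over a closed oriented $d$-manifold. Locally $E$ has a flat fibre coordinate $y\in\R^c$, unique up to a constant rotation. We write $r=|y|$ and $D_R=\{r<R\}$. The \emph{horizontal plane} $H=\ker dy$ is oriented by $\pi$. It is tangent to a foliation that preserves each level set of $r$.

A form has type $(p,q)$, and \emph{vertical degree} $q$, if it has $p$ factors from the base and $q$ factors $dy^i$. Accordingly $d=d_H+d_V$. We write
\[
\beta\equiv\beta'
\]
if $\beta-\beta'$ has no components of vertical degree $0$ or $1$. On open sets this relation is preserved by $d$. At a single point, a $d$-form satisfies $\beta\equiv0$ exactly when, as a function of the plane, it vanishes together with its differential at $H$.

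A closed $d$-form on $\overline D_1$ is exact if its integral over each component of $N$ is zero. The radial homotopy operator and the Green operator of $N$ then give a primitive, whose $C^j$ norm is controlled by the $C^{j+1}$ norm of the form.

\section{Lemmas About Holonomy}
Throughout this section $c\ge3$.

\subsection{The group}
A group has a \emph{spectral gap} in an orthogonal representation if there are a finite subset $\mathcal S$ and $\ka>0$ with $\max_{\ga\in\mathcal S}|\ga v-v|\ge\ka|v|$ for all $v$. We use two known theorems, complexifying representations when necessary.
\begin{itemize}
\item (Bourgain--Gamburd \cite{BG}; see also \cite{BS}.) A finitely generated dense subgroup of $\SO(3)$ with algebraic entries has a spectral gap in the mean-zero part of $L^2(\SO(3))$. By Peter--Weyl, it has one in every continuous representation of $\SO(3)$ without invariant vectors.
\item (Shalom \cite[Theorem 4.1]{Sh}.) Let $G_1,G_2$ be compactly generated, second countable, locally compact groups. Let $\Lambda<G_1\times G_2$ be a cocompact lattice that projects densely to each factor. A unitary representation of $\Lambda$ with non-zero reduced first cohomology has a non-zero subrepresentation that extends continuously to $G_1\times G_2$ and factors through one $G_i$.
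\end{itemize}

Let $\Ga_0=\SO(c,\Z[1/65])$. Since the quadratic form is definite, $\Ga_0$ is a cocompact lattice in $\SO(c,\Q_5)\times\SO(c,\Q_{13})$, and it is finitely presented \cite[Section 5.4]{PR}. Let $\Ga$ be its preimage in $\mathrm{Spin}(c)$.

Call a separable Hilbert space $W$ \emph{admissible} if it carries a continuous orthogonal representation of $\SO(c)$ without non-zero invariant vectors. We write $W'$ for its Hilbert ultrapower, which is a representation of the discrete group $\Ga$.

\begin{lem}\label{group}
The group $\Ga_0$ is dense in $\SO(c)$. If $W$ is admissible, then $\Ga$ has a spectral gap in $W$, and $H^0(\Ga,W')=H^1(\Ga,W')=0$.
\end{lem}
\begin{proof}
Let $\Lambda$ have finite index in $\SO(c,\Z[1/p])$, where $p=5$ or $13$. The plane rotations with cosines $3/5$ and $5/13$ have infinite order. Hence $\Lambda$ contains an irrational rotation of each coordinate plane, and it is dense.

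Suppose these finitely many rotations move a unit vector $v\in W$ by at most $t$. By Bourgain--Gamburd, $v$ is within $Ct$ of the fixed space of each coordinate copy of $\SO(3)$. Every element of $\SO(c)$ is a product of at most $c^2$ rotations of coordinate planes, so it moves $v$ by at most $Ct$. The average of $v$ over $\SO(c)$ is zero, so $t\ge1/C$. Thus $\Lambda$, and therefore $\Ga$, has a spectral gap in $W$. The same inequalities hold in $W'$.

It follows that $H^0(\Ga,W')=0$, and that $H^1(\Ga,W')=H^1(\Ga_0,W')$ equals reduced cohomology. Suppose it is non-zero. Let $G_p$ be the closure of $\Ga_0$ in $\SO(c,\Q_p)$. The finitely generated group $\Ga_0$ is a cocompact lattice in $G_5\times G_{13}$, so Shalom's theorem applies. It gives a non-zero subspace of $W'$ on which the action extends continuously to one factor, say $G_5$.

Since $G_5$ is totally disconnected, some non-zero vector is fixed by an open subgroup $U$ of $G_5\cap\SO(c,\Z_5)$. But $\Ga_0\cap U$ has finite index in $\SO(c,\Z[1/13])$, so it has a spectral gap in $W'$. This is a contradiction.
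\end{proof}

\subsection{Representing homology classes}
\begin{lem}\label{rep}
Let $d\ge2$, and let $[\Si]\in H_d(M,\Z)$ be a non-torsion class. A non-zero multiple of $[\Si]$ is represented by an immersion of a closed connected oriented manifold $N$, with a surjection $\rho:\pi_1N\to\Ga$, such that
\begin{enumerate}
\item $\rho$ is induced by a map from $N$ to a finite $2$-complex;
\item the normal bundle and the flat $\R^c$-bundle $E$ defined by $\rho$ are both trivial as vector bundles;
\item if $d\ge3$, then $H^1(\pi_1N,W')=0$ for every admissible $W$;
\item if $c=3$, then the immersion is an embedding.
\end{enumerate}
\end{lem}
\begin{proof}
Rationally, stable cohomotopy equals cohomology \cite{Se}. By the Pontryagin--Thom construction, a non-zero multiple of $[\Si]$ is therefore represented by a framed submanifold of $M\times\R^j$ for some $j$. Hirsch's theorem \cite{Hi} turns it into an immersed manifold $N_0$ in $M$ with a normal frame $e_1,\dots,e_c$. If $c=3$, a non-zero multiple of the Poincar\'e dual class is pulled back from $S^3$ \cite{Se}, and we take for $N_0$ the preimage of a regular value.

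\emph{Surgery.} We use framed surgery inside $M$, with handles of index $1$ and, when $d\ge3$, of index $2$. The core of a handle is an arc or a disc that leaves the submanifold in the direction $e_1$. Since $c\ge3$, general position makes the cores embedded and disjoint. It also makes them meet the submanifold only along their boundaries, away from multiple points.

The fields $e_2,\dots,e_c$ extend as a normal frame along a core. For a disc this holds because the Stiefel manifold $V_{c-1}(\R^{n-2})$ is simply connected. The remaining normal directions thicken the core to a $(d+1)$-dimensional handle. The surgered manifold is again framed, represents the same class, and has no new multiple points.

When $d=3$ the extension over a disc can be changed by $\pi_2(\SO(c+1)/\SO(2))$, whose image in $\pi_1\SO(2)$ is $2\Z$. So the framing of each surgery circle can be changed by any even integer.

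Use $1$-handles to make $N_0$ connected. Then attach, inside a small ball, one $1$-handle for each generator of $\Ga$, and call the result $N_1$. If $d=2$, set $N=N_1$. If $d\ge3$, then $\pi_1N_1$ is the free product of $\pi_1N_0$ and a free group, and it surjects onto
\[
\Pi=\pi_1N_0\times\Ga.
\]
The kernel is normally generated by finitely many disjoint circles. They are null-homotopic in $M$, because $\pi_1N_1\to\pi_1M$ factors through $\Pi$. Let $N$ be the result of surgery on these circles.

Collapsing $N_0$ in the trace of the surgeries gives a $2$-complex, up to homotopy, whose fundamental group surjects onto $\Ga$. This defines $\rho$ and proves (1). A $\mathrm{Spin}(c)$-bundle over a $2$-complex is trivial, which proves (2). Property (4) is clear.

\emph{Cohomology.} Let $z$ be a cocycle of $\Pi$ in $W'$. For $a\in\pi_1N_0$ and $\ga\in\Ga$ we have $(\ga-1)z(a)=(a-1)z(\ga)=0$. By Lemma \ref{group}, $z(a)=0$ and $z$ is a coboundary. So $H^1(\Pi,W')=0$. If $d\ge4$, then $\pi_1N=\Pi$, and (3) follows.

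Let $d=3$. Let $L\subset N_1$ be the exterior of the circles, with meridians $m_j$ and longitudes $l_j$ given by an allowed framing. Orient each pair $(m_j,l_j)$ positively in $\pd L$. We perform the surgery that kills $l_jm_j^q$, with $q$ large and even. Both $m_j$ and $l_j$ act trivially on $W'$.

A cocycle of $\pi_1N$ is a cocycle $z$ of $\pi_1L$ with $z(l_j)=-qz(m_j)$. Put $v^2=\sum|z(m_j)|^2$. The implied constants below do not depend on $q$, $W$ or $z$.

Lift generators of $\pi_1N_0$, and the free generators, to $\pi_1L$. Each relator of $\pi_1N_0$ becomes a fixed product of conjugates of the $m_j^{\pm1}$, so $z$ is $O(v)$ on it. As $\pi_1N_0$ acts trivially, this says that the values of $z$ on the lifted generators satisfy a fixed finite system of linear equations up to $O(v)$. Changing these values by $O(v)$, we obtain a homomorphism $\pi_1N_0\to W'$. Together with the values of $z$ on the free generators, it defines a cocycle $z'$ of $\pi_1N_1$. On $\pi_1L$ we have
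\[
z'(m_j)=0,\qquad z'(l_j)=z(l_j)+O(v).
\]
The cup product $\langle z\cup z'\rangle\in H^2(L,\R)$ vanishes on $[\pd L]$. Therefore
\[
0=\sum_j\big(\langle z(m_j),z'(l_j)\rangle-\langle z(l_j),z'(m_j)\rangle\big)=-qv^2+O(v^2).
\]
For large $q$ this forces $v=0$. Then $z$ vanishes on all $m_j$ and $l_j$, so it descends to $\Pi$ and is a coboundary.
\end{proof}

\subsection{Linear estimates}
\begin{lem}\label{lin}
Let $d\ge3$, and give the manifold $N$ of Lemma \ref{rep} any metric. Consider the flat Hilbert bundle on $N$ defined by an admissible $W$.
\begin{enumerate}
\item Its sections satisfy $\int|u|^2\le C\int|\nabla u|^2$.
\item Let $j\ge1$. Every closed form $\beta$ of degree $d-1$ or $d$ and class $C^j$, with values in this bundle, has a primitive $\eta$ with $\|\eta\|_{C^j}\le C\|\beta\|_{C^j}$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a compact connected smooth domain in the universal cover that contains a fundamental domain and its translates by lifts of the set $\mathcal S$ in the spectral gap. By the Poincar\'e inequality, on this domain $u$ is within $C\|\nabla u\|_{L^2}$ of a constant $v$ in $L^2$. Equivariance gives $|\ga v-v|\le C\|\nabla u\|_{L^2}$ for $\ga\in\mathcal S$. The spectral gap then bounds $|v|$, which proves (1).

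Triangulate $N$. The combinatorial Laplacians with coefficients in $W$ are invertible in degrees $0$ and $1$. Otherwise a sequence of almost harmonic unit cochains would define a non-zero cocycle with coefficients in $W'$, orthogonal to all coboundaries. This would contradict Lemma \ref{group} or Lemma \ref{rep}(3).

The chain complex is the adjoint of the cochain complex, so $H_0(N,W)=H_1(N,W)=0$. By Poincar\'e duality with local coefficients, $H^d(N,W)=H^{d-1}(N,W)=0$. By the Poincar\'e lemma, the forms of class $C^j$ with differential of class $C^j$ give a fine resolution of the local system. So a $C^j$ primitive exists, and the open mapping theorem gives the estimate.
\end{proof}

\section{Lemmas About Calibrations}\label{seccal}
Let $d\ge2$ and $c\ge3$. Let $N=N_1\sqcup\dots\sqcup N_b$ be a union of manifolds given by Lemma \ref{rep}, whose classes are linearly independent in $H_d(M,\R)$. Perturb the immersion $\iota:N\to M$ to be self-transverse, and identify its normal bundle with $E$. We assume that
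\begin{equation}\label{ass}
c\ge4,\quad\text{or}\quad\iota\text{ is an embedding.}
\end{equation}
Fix smooth closed $d$-forms $\Theta_a$ on $M$ with $\int_{N_{a'}}\Theta_a=\delta_{aa'}$.

\subsection{Crossings}
Intersection numbers may force the sheets of $N$ to cross. The next two lemmas allow us to treat the sheets independently.

\begin{lem}\label{charts}
There are metrics $g_1$ on $M$ and $h$ on $N$, and an extension of $\iota$ to a local isometry $(D_2,h+|dy|^2)\to(M,g_1)$, with the following properties.
\begin{enumerate}
\item $M$ is covered by charts $O$ isometric to open subsets of Riemannian products $Y\times(\R^c)^m$, with $m\ge0$. The part of $\overline D_1$ over $O$ consists of $m$ sheets. The $i$-th sheet is mapped bijectively onto $O\cap\{|y_i|\le1\}$, and the projection $y_i$ to the $i$-th copy of $\R^c$ is its flat fibre coordinate.
\item Each $N_a$ contains a connected open set $N_a^\circ$ whose fundamental group surjects onto $\Ga$, such that each point of $\iota(\overline D_1|_{N_a^\circ})$ has only one preimage in $\overline D_1$.
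\end{enumerate}
\end{lem}
\begin{proof}
Start with any tubular neighborhood. Near a point with $m$ preimages in $N$, it gives maps $y_1,\dots,y_m$ to $\R^c$, unique up to order and constant rotations. By transversality they are jointly a submersion.

Let $K_m$ be the compact set of points with at least $m$ preimages. We construct $g_1$ near $K_m$ by descending induction, so that near each point it is a product with the $y_i$ as Euclidean coordinates. Suppose this has been done near $K_{m+1}$. Extend the metric arbitrarily from a smaller neighborhood. Let $g_Y$ be the induced metric on the manifold $Y=K_m\setminus K_{m+1}$, and let $p$ be the normal projection onto $Y$. Near $Y$, replace the metric by
\[
p^*g_Y+\sum_{i=1}^m|dy_i|^2.
\]
This changes nothing near those points of $Y$ that are close to $K_{m+1}$. So we obtain a metric of the required form near $K_m$.

Finally extend $g_1$ to $M$, and extend $\iota$ by the normal exponential map. A sufficiently thin tube has property (1), with a small radius in place of $1$. The multiple points have codimension $c$ in $N$, so they miss a generic bouquet of loops generating $\pi_1N_a$. A small neighborhood of this bouquet has property (2) once the tube is thin enough. Now rescale.
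\end{proof}

We write $\vol$ for the volume form of $h$. For a compactly supported form $\eta$ on $D_1$, we write $\iota_!\eta$ for the form on $M$ obtained by summing over the sheets.

\begin{lem}\label{crt}
Let $\Psi$ be a diffeomorphism of $D_1$ that is $C^5$-close to the identity and equals the identity outside $D_{1/2}$. Put $\iota'=\iota\circ\Psi$. For every $(d-1)$-form $\eta$ of class $C^3$ supported in $\overline D_{3/4}$, there is a form $\tilde\eta$ on $M$ with
\[
\iota'^*\tilde\eta\equiv\eta\ \text{ on }D_1,\qquad\|\tilde\eta\|_{C^3}\le C\|\eta\|_{C^3}.
\]
If $\Psi$ is the identity and $\eta$ has vertical degree at most $1$, one can take $\tilde\eta=\iota_!\eta$.
\end{lem}
\begin{proof}
Work in a chart of Lemma \ref{charts}. Let $y_i'$ be the flat coordinate of the $i$-th sheet of $\iota'$, extended by $y_i$. The components of $dy_1',\dots,dy_m'$, together with a coframe of $Y$, form a coframe.

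Expand the form given by $\eta$ on the $i$-th sheet in this coframe, and discard the monomials with two or more factors from $dy'_i$. A remaining monomial omits exactly $c+1$ elements of the coframe, and at least $c-1$ of them belong to $dy_i'$. Hence it contains at least $c-2$ factors from $dy'_j$ for each $j\ne i$. If there is such a $j$, then $c-2\ge2$ by \eqref{ass}, so the monomial is $\equiv0$ on the $j$-th sheet.

The sum over $i$ therefore solves the problem in the chart. The required congruence is a pointwise affine condition, so a partition of unity finishes the proof.
\end{proof}

\begin{lem}\label{approx}
Every continuous $d$-form on $M$ can be approximated, uniformly at the points of $\iota(N)$, by smooth closed forms on $M$.
\end{lem}
\begin{proof}
By Hahn--Banach, it suffices to consider a current $T$ of finite mass, supported in $\iota(N)$, that vanishes on all closed forms, and to show that $T=0$. Such a $T$ is a null-homologous normal cycle. It gives no mass to the set of multiple points, which is $\mathcal H^d$-null \cite[4.1.21]{HF}. Each $N_a$ stays connected when the multiple points are removed. By the constancy theorem \cite[4.1.31]{HF}, $T$ is a linear combination of the cycles $\iota_\#N_a$. Their classes are independent, so $T=0$.
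\end{proof}

\subsection{The model metric}
\begin{lem}\label{model}
There are $\delta\in(0,1/4)$ and a smooth metric $g_0$ on $M$ with the following properties. Put $r_0=\delta/2$, $X=\{r=r_0\}\subset E$ and $Z=\{\iota_*H_x:x\in X\}$.
\begin{enumerate}
\item On $D_{3\delta/4}$ we have $\iota^*g_0=h_r+w(x,r)|dy|^2$, where $x\in N$ and the $h_r$ are metrics on $N$ with volume forms $e^{s(r)}\vol$. Moreover $s(r_0)=s'(r_0)=0<s''(r_0)$.
\item For each of the $2^b$ orientations of $N$, there is a smooth closed form $\Phi$ that is sharp along $Z$ in $g_0$ and satisfies $\iota^*\Phi\equiv\pi^*\vol$ on $D_\delta$.
\end{enumerate}
\end{lem}
Distinct sheets have distinct horizontal planes, so $Z$ is an embedded copy of $X$ in $\Gr$.

\begin{proof}
Norms without a subscript refer to $g_1$, and planes are normalized in $g_1$. We will choose small constants $s_0$, $\e$ and $\delta$, in this order. The constants $C$ do not depend on them.

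\emph{Step 1: the form.} Let $0\le\chi_1\le1$ be a smooth cutoff that equals $1$ on $[0,1/2]$ and is supported in $[0,3/4)$. Put
\[
\Phi'=\iota_!(\chi_1(r)\pi^*\vol)=\sum_i\chi_1(|y_i|)\phi_i,
\]
where $\phi_i$ is dual to the horizontal plane $\xi_i$ of the $i$-th sheet. On every other sheet, $\phi_i$ has vertical degree $c\ge3$.

By Lemma \ref{approx}, after adding small multiples of the $\Theta_a$, there is a closed form $\Theta$ with
\[
|\Theta-\Phi'|<\e\ \text{ on }\iota(N),\qquad\int_{N_a}\Theta=\int_{N_a}\vol.
\]
The form $\psi=\pi^*\vol-\iota^*\Theta$ is closed. Along the zero section its components of vertical degree $0$, $1$ and $2$ are $O(\e)$. Its pullback to $N$ equals $d\eta_N$, with $|\eta_N|+|d\eta_N|\le C\e$.

The radial homotopy formula gives $\psi=\pi^*d\eta_N+d\eta_1$. Here the component of $\eta_1$ of vertical degree $q$ is
\[
\frac1{q+1}\Big(\sum_l y^l\pd_{y^l}\Big)\lrcorner\,\psi^{(q+1)}(x,0)+O(r^2),
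\]
where $\psi^{(q+1)}$ is the component of vertical degree $q+1$. Let $\eta_2$ be the part of $\eta_1$ of vertical degree at most $1$. For $\delta$ small, $|\eta_2|\le C\e r$ and $|d\eta_2|\le C\e$ on $D_{2\delta}$. Hence
\[
\eta=\chi_1(r)\pi^*\eta_N+\chi_1(r/2\delta)\eta_2
\]
satisfies $|d\eta|\le C\e$ everywhere, and $d\eta\equiv\psi$ on $D_\delta$. Put $\Phi=\Theta+d\iota_!\eta$. By Lemma \ref{crt}, and for $\delta$ small,
\begin{equation}\label{Phi}
\iota^*\Phi\equiv\pi^*\vol\ \text{ on }\overline D_\delta,\qquad|\Phi-\Phi'|\le C\e\ \text{ on }\iota(\overline D_\delta).
\end{equation}
We use the same $\delta$ for all orientations.

\emph{Step 2: the comass of $\Phi'$.} Fix a point of $\iota(\overline D_\delta)$ and a plane $\xi$ there. Consider the sheets through this point with $|y_i|\le3/4$, and put $\theta=\min_i|\xi-\xi_i|$.

The number $|\phi_i(\xi)|$ is the Jacobian of the orthogonal projection of $\xi^\perp$ to $\xi_i^\perp$. The spaces $\xi_i^\perp$ are mutually orthogonal. The inequality of arithmetic and geometric means therefore gives $\sum|\phi_i(\xi)|^{2/c}\le1$. With $t=\max_i\max(\phi_i(\xi),0)$ we get $\Phi'(\xi)\le t^{1-2/c}\le t^{1/3}$. Since $\theta^2\le4(1-t)$,
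\begin{equation}\label{twelve}
1-\Phi'(\xi)\ge\theta^2/12.
\end{equation}

\emph{Step 3: the metric.} Choose a smooth $s:[0,\infty)\to[0,s_0]$, supported in $[0,1)$, that equals $s_0$ near $0$ and on $[\delta,3/4]$. We require that its only zero in $[0,3/4]$ is a non-degenerate minimum at $r_0$. Let $\Pr_i$ be the orthogonal projection onto $\xi_i^\perp$, and put
\[
A=\sum_is(|y_i|)\Big(\frac1d\mathrm{Id}-\frac1c{\Pr}_i\Big),\qquad g_2=g_1(e^A\cdot,e^A\cdot).
\]
The symmetric map $A$ preserves $\xi_i$, and its trace on $\xi_i$ is $s(|y_i|)$. So $\xi_i$ is a critical point of $\xi\mapsto|\xi|_{g_2}$, with value $e^{s(|y_i|)}$. The terms of $A$ with index $j\ne i$ are independent of $y_i$ and are scalar on $\xi_i^\perp$. Thus $g_2$ satisfies (1).

At a point of $\iota(\overline D_\delta)$ write
\[
|\xi|_{g_2}-\Phi(\xi)=1-\Phi'(\xi)+R(\xi).
\]
On the Grassmannian of this point, $\|R\|_{C^2}\le C(s_0+\e)$. Let $\xi_i$ realize the minimum $\theta$. By \eqref{Phi} there are two cases.
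\begin{itemize}
\item If $|y_i|\le\delta$, then $R(\xi_i)\ge s(|y_i|)$ and $\nabla R(\xi_i)=0$.
\item If $\delta<|y_i|\le3/4$, then $R(\xi_i)\ge s_0-C\e$ and $|\nabla R(\xi_i)|\le C\e$.
\end{itemize}
Take $s_0$ small and $\e\ll s_0$. In both cases Taylor's formula and \eqref{twelve} give
\[
|\xi|_{g_2}-\Phi(\xi)\ge\frac{\theta^2}{24}+\frac{s(|y_i|)}2\ge\ka\dist(\xi,Z)^2.
\]
The left side vanishes on $Z$. To obtain $g_0$, multiply $g_2$ by a smooth function that is at least $1$, equals $1$ on $\iota(\overline D_{3\delta/4})$, and is so large outside $\iota(D_\delta)$ that $\Phi$ has comass at most $1/2$ there.
\end{proof}

From now on $F\subset\R^c$ is the sphere of radius $r_0$, and $P$ is the radial projection onto $X$. We fix a cutoff $0\le\chi(r)\le1$ that equals $1$ near $r_0$ and is supported in $\{|r-r_0|<r_0/4\}$.

\subsection{Persistence}
\begin{lem}\label{persist}
Let $d\ge3$. There is $J$ such that every smooth metric $g$ sufficiently $C^J$-close to $g_0$ has the following property. There is a fibre-preserving $\Psi$ as in Lemma \ref{crt} such that, for each orientation of $N$, some closed form $\Phi_g$ is sharp in $g$ along
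\[
Z_g=\{\iota'_*H_x:x\in X\},\qquad\iota'=\iota\circ\Psi.
\]
\end{lem}
\begin{proof}
We call an object \emph{small} if it tends to zero in $C^j$ as $g\to g_0$ in $C^J$, where $j$ can be made as large as we like by increasing $J$ and the Sobolev indices below. There are finitely many steps, and five derivatives suffice at the end.

\emph{Step 1: the leaves.} Let $u$ be a section of $\pi^*E$ over $X$. Locally it defines a graph $x\mapsto y+u(x,y)$ for each $y\in F$. Let $\mathcal M_g(u)$ be the Euler--Lagrange expression of the area of these graphs in $\iota^*g$, relative to $\vol$. The transition maps of $E$ are constant rotations, so $\mathcal M_g(u)$ is again a section of $\pi^*E$. It is a smooth function of $(x,y,u,\nabla u,\nabla^2u)$, where $\nabla$ differentiates \emph{only in $x$}.

Fix a large integer $\sigma$, and give $\mathcal W=H^\sigma(F,\R^c)$ an $\SO(c)$-invariant norm. Regard $u$ as a section of the flat Hilbert bundle on $N$ with fibre $\mathcal W$. By the Leibniz rule and Sobolev embedding in each variable, $H^\sigma(N,H^\sigma(F))$ is a Banach algebra on which composition with smooth functions is smooth. Hence $\mathcal M_g$ is a $C^1$ map from a small ball in $H^{\sigma+2}(N,\mathcal W)$ to $H^\sigma(N,\mathcal W)$. It converges to $\mathcal M_{g_0}$ in $C^1$ as $g\to g_0$ in $C^J$.

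By Lemma \ref{model}(1), the area integrand of $g_0$ is
\[
1+\tfrac12w|\nabla u|^2+\tfrac12s''(r_0)|u^{\mathrm{rad}}|^2+\text{terms of order at least three}.
\]
Here $u^{\mathrm{rad}}$ is the component along $y$, and $w$ and the metric on $N$ are taken at $r=r_0$. So $\mathcal M_{g_0}(0)=0$, and the linearization is
\[
Lu=-\operatorname{div}(w\nabla u)+s''(r_0)u^{\mathrm{rad}}.
\]
The space $\mathcal W$ splits invariantly into radial and tangential fields, and $L$ acts on each part as a scalar elliptic operator. It is coercive on the radial part because $s''(r_0)>0$. It is coercive on the tangential part by Lemma \ref{lin}(1), because $F$ has no non-zero $\SO(c)$-invariant tangent field.

The Lax--Milgram lemma and the local elliptic estimates, summed over an orthonormal basis of the fibre, show that $L:H^{\sigma+2}\to H^\sigma$ is an isomorphism. The contraction $u\mapsto u-L^{-1}\mathcal M_g(u)$ then gives a small solution of $\mathcal M_g(u)=0$. Put
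\[
\Psi(x,y)=\big(x,\;y+\chi(r)\,u(P(x,y))\big).
\]
The horizontal leaves in $X$ are minimal submanifolds of $(D_1,g')$, where $g'=\iota'^*g$.

\emph{Step 2: a closed form on $X$.} Let $\tau$ be the $d$-form on $D_1$ that is $g'$-dual to the $g'$-unit horizontal $d$-vector. By the first variation formula, the restriction of $v\lrcorner\,d\tau$ to a leaf is its volume form times minus the inner product of $v$ with its mean curvature. Thus
\begin{equation}\label{rummler}
d\tau\equiv0\quad\text{at the points of }X.
\end{equation}
Let $\tau_X$ be the pullback of $\tau$ to $X$. Then $\tau_X-\pi^*\vol$ is small.

Regard forms of type $(p,q)$ on $X$ as $p$-forms on $N$ with values in a Sobolev space of $q$-forms on $F$. The spaces of mean-zero functions and of $1$-forms on $F$ are admissible. Apply Lemma \ref{lin}(2) to the part of $\tau_X^{d,0}$ with fibrewise mean zero, and ordinary Hodge theory on $N$ to its fibrewise mean. This gives
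\[
\tau_X^{d,0}=\lambda\pi^*\vol+d_H\eta_0.
\]
Here $\eta_0$ is small and of type $(d-1,0)$, and $\lambda$ equals a constant $\lambda_a$ close to $1$ over $N_a$. By \eqref{rummler},
\[
d_H\big(\tau_X^{d-1,1}-d_V\eta_0\big)=d_H\tau_X^{d-1,1}+d_V\tau_X^{d,0}=0.
\]
Lemma \ref{lin}(2), now in degree $d-1$, gives a small $\eta_1$ of type $(d-2,1)$ with $\tau_X^{d-1,1}-d_V\eta_0=d_H\eta_1$. Hence
\begin{equation}\label{onX}
\tau_X\equiv\lambda\pi^*\vol+d(\eta_0+\eta_1).
\end{equation}

\emph{Step 3: a closed form near $X$.} Let $\zeta$ be the pullback of $\pd_r\lrcorner\,\tau$ to $X$. It is small. Put
\[
\eta_2=P^*(\eta_0+\eta_1)+(r-r_0)P^*\zeta,\qquad\phi=\lambda\pi^*\vol+d\eta_2.
\]
At the points of $X$ we have $\tau=P^*\tau_X+dr\wedge P^*\zeta$. So $\beta=\phi-\tau$ satisfies $\beta\equiv0$ there, by \eqref{onX}. Also $d\beta\equiv0$ there, by \eqref{rummler}.

Evaluate $d\beta$ on $\pd_r$ and $d$ horizontal coordinate fields. The terms with a horizontal derivative vanish on $X$, and we obtain $\pd_r\beta^{d,0}=0$ on $X$. Therefore $\beta$, as a function on the Grassmann bundle, vanishes together with its differential at each $H_x$ with $x\in X$. The same is true of $1-\tau(\xi)/|\xi|_{g'}$, which has its minimum value $0$ at these planes. So it is also true of $1-\phi(\xi)/|\xi|_{g'}$.

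\emph{Step 4: a closed form on $M$.} Put $\Phi_1=\Phi+\sum_a(\lambda_a-1)\big(\int_{N_a}\vol\big)\Theta_a$. The closed form
\[
(\lambda-1)\pi^*\vol+\iota^*\Phi-\iota'^*\Phi_1
\]
is small and has integral zero on each $N_a$. So it equals $d\eta_3$, with $\eta_3$ small. Near $X$ we have $\iota^*\Phi\equiv\pi^*\vol$, and hence $\phi-\iota'^*\Phi_1\equiv d(\eta_2+\eta_3)$.

Apply Lemma \ref{crt} to $\eta=\chi(r)(\eta_2+\eta_3)$, and put $\Phi_g=\Phi_1+d\tilde\eta$. Then $\Phi_g$ is $C^2$-close to $\Phi$, and $\iota'^*\Phi_g\equiv\phi$ in a neighborhood of $X$. By Step 3, the function $G_g=1-\Phi_g(\xi)/|\xi|_g$ vanishes together with its differential on $Z_g$.

The corresponding function $G_0$ of $(\Phi,g_0)$ is uniformly convex on the normal discs of a thin tubular neighborhood of $Z$. It has a positive lower bound outside this neighborhood. Since $G_g$ is $C^2$-close to $G_0$, it has both properties too. Since $Z_g$ is $C^1$-close to $Z$, it meets each normal disc in one point. This is a critical point of $G_g$ with value zero. Thus $G_g\ge\ka\dist(\cdot,Z_g)^2$.
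\end{proof}

\section{Proof of Theorems \ref{main} and \ref{border}}
We keep the setting of Section \ref{seccal}. If $d\ge3$, let $g$ be any metric as in Lemma \ref{persist}. If $d=2$, let $g=g_0$, $\iota'=\iota$, $\Phi_g=\Phi$ and $Z_g=Z$. Put $f=\dim F=c-1$.

\subsection{Finite configurations}
By Lemma \ref{group}, a finite set $\mathcal S\subset\Ga$ has a spectral gap on the mean-zero functions in $L^2(F)$. For a signed measure $\nu$ on $F$, let $\|\nu\|_*$ be its norm in the dual of $C^1(F)$.

\begin{lem}\label{atoms}
If $\nu$ is supported on at most $Q$ points, where $Q\ge1$, then
\[
|\nu(F)|\le CQ^{1/f}\max_{\ga\in\mathcal S}\|\ga\nu-\nu\|_*.
\]
\end{lem}
\begin{proof}
Let $p$ be the convolution of $\nu$ with a rotation-invariant mollifier of radius $\ka Q^{-1/f}$. For $\ka$ small, $p$ vanishes on half of $F$. By duality,
\[
\|\ga p-p\|_{L^1}\le CQ^{1/f}\|\ga\nu-\nu\|_*.
\]
Put $v=|p|^{1/2}$, and let $\bar v$ be its mean. Since $v$ vanishes on half of $F$,
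\[
|\nu(F)|\le\|v\|_{L^2}^2\le2\|v-\bar v\|_{L^2}^2\le C\max_{\ga\in\mathcal S}\|\ga v-v\|_{L^2}^2.
\]
Finally, $|\ga v-v|^2\le|\ga p-p|$ pointwise.
\end{proof}

\subsection{Integral cycles must tilt}
\begin{lem}\label{tilt}
Let $S$ be an integral cycle with real class $\sum t_a[N_a]$, and put $\Tilt(S)=\int\dist(\vec S,Z_g)\,d\|S\|$. Then, for each $a$,
\[
|t_a|\le C(1+\ms(S))^{1/f}\Tilt(S).
\]
\end{lem}
\begin{proof}
By Lemma \ref{charts}(2), $\iota'$ identifies $U=D_1|_{N_a^\circ}$ with an open subset of $M$ that meets no other sheet. In $U$, slice $S$ by $\pi$ \cite[4.3]{HF}. For almost every $x$ the slice $S_x$ is a finite sum of points with integer weights, and $\int\ms(S_x)\,dx\le C\ms(S)$. The measure $\nu_x=P_\#(\chi S_x)$ on the sphere over $x$ has at most $\ms(S_x)$ atoms.

We first bound the variation of $x\mapsto\nu_x$, following the slicing estimate of \cite{JS,AK}. Let $\zeta$ be a form of type $(d-1,0)$ on $X$, supported over a fixed compact subset of $N_a^\circ$. Then $d(\chi P^*\zeta)$ is the sum of $\chi P^*d_H\zeta$ and a form of type $(d-1,1)$. The latter vanishes on horizontal planes and is bounded by $C\sup_x\|\zeta(x,\cdot)\|_{C^1(F)}$.

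Over a compact subset of $U$, the distance from a plane $\xi$ to the horizontal plane at the same point is at most $C\dist(\xi,Z_g)$. Since $\pd S=0$, we obtain
\begin{equation}\label{bv}
\Big|\int_{N_a^\circ}\nu_x(d_H\zeta)\Big|\le C\Tilt(S)\sup_x\|\zeta(x,\cdot)\|_{C^1(F)}.
\end{equation}

On the universal cover of $N_a^\circ$, the map $x\mapsto\nu_x\in C^1(F)^*$ is equivariant. By \eqref{bv}, its mollifications in a fixed coordinate ball satisfy $\int\|\nabla_x\nu\|_*\le C\Tilt(S)$. Integrating along segments and passing to the limit gives $\iint\|\nu_x-\nu_{x'}\|_*\le C\Tilt(S)$ on that ball.

Fix a small ball $B$ and a smooth $d$-form $\omega\ge0$ of integral $1$ supported in it. Put $\bar\nu=\int\nu_x\,\omega$. Chains of overlapping balls join $B$ to its translates by lifts of the elements of $\mathcal S$. Hence
\[
\int_B\|\ga\nu_x-\bar\nu\|_*\,dx\le C\Tilt(S)\qquad\text{for }\ga\in\mathcal S\cup\{1\}.
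\]
By Chebyshev's inequality, there is $x\in B$ at which all these integrands are at most $C\Tilt(S)$ and $\ms(S_x)\le C\ms(S)$. Lemma \ref{atoms}, applied to $\nu_x$, gives
\[
|\bar\nu(F)|\le C(1+\ms(S))^{1/f}\Tilt(S).
\]

It remains to compare $\bar\nu(F)=S(\chi\pi^*\omega)$ with $t_a$. Here $\omega$ is regarded as a form on $N$, and $\chi\pi^*\omega$ as a form on $M$ supported in $U$. The form $\pi^*\omega-\iota'^*\Theta_a$ is exact on $D_1$. By Lemma \ref{crt}, there is a closed $C^2$ form $\Theta$, cohomologous to $\Theta_a$, with $\iota'^*\Theta\equiv\pi^*\omega$ near $X$. The fixed $C^1$ form $\chi\pi^*\omega-\Theta$ vanishes on the planes of $Z_g$, and $S(\Theta)=t_a$. Therefore $|\bar\nu(F)-t_a|\le C\Tilt(S)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Choose the $N_a$ so that their classes form a basis of $H_d(M,\R)$. Let $\Omega$ be the neighborhood of $g_0$ given by Lemma \ref{persist}. If $H_d(M,\R)=0$, any metric will do.

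\emph{The real minimizers.} Let $T_a$ be the push-forward by $\iota'$ of the average of the horizontal leaves of $X|_{N_a}$, taken with respect to the round probability measure on $F$. This measure is holonomy invariant, so $T_a$ is a well-defined cycle. Shrinking the fibres shows that $T_a$ is homologous to $N_a$.

Given a class $\sum t_a[N_a]$, orient $N$ so that all $t_a\ge0$. The corresponding form $\Phi_g$ calibrates $\sum t_aT_a$, so this cycle minimizes mass.

Let $T$ be any minimizer in the same class. It is also calibrated by $\Phi_g$, so the measure $V$ in \eqref{var} is supported in $Z_g\cong X$. Thus $T(\beta)=\int_X\iota'^*\beta(H)\,d\mu$ for a positive measure $\mu$ on $X$, where $H$ is normalized by $\pi^*\vol(H)=1$.

Let $\zeta$ be a smooth form of type $(d-1,0)$ on $X$. Applying Lemma \ref{crt} to $\chi P^*\zeta$ and using $\pd T=0$, we get $\int d_H\zeta(H)\,d\mu=0$. So $\mu$ is locally the product of $\vol$ with a $\Ga$-invariant measure on $F$. By the density of $\Ga_0$, this measure is a multiple of the round one. Hence $T$ is a combination of the $T_a$, and its class determines the coefficients.

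The measure $\|T\|$ is absolutely continuous with respect to $\mathcal H^{n-1}$ on $\iota'(X)$, and $n-1>d$. This proves the second assertion.

\emph{The gap.} There are finitely many non-zero torsion classes, and each has a positive gap. Let $[\Si]$ be a non-torsion class with real class $\sum t_a[N_a]$, and put $k=\mina_\R^g([\Si])$. Then $k$ has a positive lower bound independent of $[\Si]$, and $k\le C\max_a|t_a|$.

Let $S$ be an integral minimizer in $[\Si]$. If $\ms(S)>2k$, the gap exceeds $k$ and we are done. Otherwise Lemma \ref{tilt} gives $\Tilt(S)\ge\ka k^{1-1/f}$. By sharpness and the Cauchy--Schwarz inequality,
\[
\Gap_g([\Si])=\int\big(1-\Phi_g(\vec S)\big)\,d\|S\|\ge\ka\frac{\Tilt(S)^2}{\ms(S)}\ge\ka k^{1-2/f}.
\]
This is the third assertion. The class of a calibrated integral cycle has gap zero, so it is the zero class, and then the cycle has mass zero. This is the first assertion.\qed

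\subsection{Proof of Theorem \ref{border}}
If $d\ge3$ and $c=3$, take $b=1$, with $N$ given by Lemma \ref{rep} for $[\Si]$. If $d=2$ and $c\ge3$, take a basis as before. In both cases $\iota$ is an embedding, by Lemma \ref{rep}(4) or by general position. So \eqref{ass} holds, and the preceding proof applies to all classes in the span of the $[N_a]$.\qed

\section{Proof of Theorem \ref{upper}}
The next lemma rounds a real chain by rounding a primitive, a device also used in \cite{CDMW}.

\begin{lem}\label{round}
Let $S$ be an integral $d$-current. Let $R$ be a real normal current such that $S+R$ is a cycle in the real class of $[\Si]$. Then, for $0<s\le1$,
\[
\mina^g_\Z([\Si])\le\ms(S)+C\big(\ms(R)+s\ms(\pd S)+s^{-c}\big).
\]
\end{lem}
\begin{proof}
Subdivide a fixed Lipschitz cubulation of $M$ into $O(s^{-n})$ cubes of side comparable to $s$. The deformation theorem \cite[4.2.9]{HF}, carried out cell by cell, gives $R=R_1+Q+\pd U$. Here $R_1$ is a real cellular chain, $Q$ is integral because $\pd R=-\pd S$ is integral, and
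\[
\ms(R_1)+\ms(Q)\le C\big(\ms(R)+s\ms(\pd S)\big).
\]
The integral current $S+Q$ has cellular boundary. So it differs from an integral cellular chain $S_1$ by an integral boundary.

Let $\Si_1$ be an integral cellular cycle in $[\Si]$. Then $S_1+R_1-\Si_1=\pd W$ for a real cellular chain $W$. Round the coefficients of $W$ down to get an integral chain $W_1$, and put
\[
R_2=R_1-\pd(W-W_1)=\Si_1-S_1+\pd W_1.
\]
This chain is integral, and $\ms(R_2)\le\ms(R_1)+Cs^{d-n}$. The cycle $S+Q+R_2$ lies in $[\Si]$.
\end{proof}

Embed $M$ isometrically in $\R^m$. After rescaling, the nearest point projection $\Pi$ is a smooth submersion on the $2$-neighborhood of $M$. For $|z|\le1$, define $f_z:M\to M$ by $f_z(x)=\Pi(x+z)$.

Let $T$ be a real minimizer in the class of $[\Si]$, with mass $k$, and let $V$ be as in \eqref{var}. Only finitely many integral classes have $k$ below a given bound, so we may assume that $k$ is large. Let $\e$ be comparable to $k^{-1/(3c+2)}$.

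\subsection{Random discs}
For a plane $\xi$ at $x\in M$ and a vector $w\in\xi^\perp\subset\R^m$ with $|w|<\e$, let
\[
\Delta(\xi,w)=\Pi_\#\big((x+w+\xi)\cap B_\e(x)\big).
\]
For small $\e$ the map $\Pi$ is uniformly bi-Lipschitz on these flat discs. Hence, for all $p$ and $t$,
\begin{equation}\label{disc}
\ms(\Delta)\le C\e^d,\qquad\ms(\pd\Delta)\le C\e^{d-1},\qquad\|\pd\Delta\|(B_t(p))\le Ct^{d-1}.
\end{equation}
The measure $d\Lambda=|B_\e|^{-1}\,dw\,dV$ has total mass $q$, a dimensional constant times $k\e^{-d}$. We adjust $\e$ so that $q$ is an integer. By Fubini's theorem,
\[
T_\e:=\int\Delta\,d\Lambda=\frac1{|B_\e|}\int_{B_\e}(f_z)_\#T\,dz,
\]
which is a cycle homologous to $T$. For a unit plane $\xi$ at $x$, the function $z\mapsto|D\Pi(x+z)\xi|$ is smooth near $0$ and equals $1$ at $0$. Its linear term has mean zero on $B_\e$. Thus $\int\ms(\Delta)\,d\Lambda\le k(1+C\e^2)$.

Let $S$ be the sum of $q$ independent random discs with law $\Lambda/q$, and put $B=k/\e$. Then
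\begin{equation}\label{mean}
\mathbb ES=T_\e,\qquad\mathbb E\ms(S)\le k+Ck\e^2,\qquad\ms(\pd S)\le CB.
\end{equation}
Each summand of $\pd S$ has mean zero.

\subsection{Filling the boundary}
We estimate the fluctuation of $\pd S$ scale by scale, as in the theory of random matchings and random fillings \cite{AKT,Man}. Let $A_t$ be the average of $(f_{tz})_\#$ over $z\in B_1$. The homotopy formula reads
\[
A_1S-S=\pd\int_0^1K_tS\,dt+\int_0^1K_t\pd S\,dt.
\]
Here $K_tY(\beta)$ is the average over $z\in B_1$ of the value of $Y$ on the form $(z\lrcorner\,\Pi^*\beta)(\cdot+tz)$. In particular $\ms(K_tY)\le C\ms(Y)$.

The image of Lebesgue measure on $B_1$ under $z\mapsto\Pi(x+tz)$ is supported in $B_{2t}(x)$ and has density at most $Ct^{-n}$. So $K_tY$ is given by a bounded multivector field, with
\[
|K_tY|(p)\le Ct^{-n}\|Y\|(B_{2t}(p)).
\]
By \eqref{disc}, $\|K_t\pd\Delta\|_{L^2}^2\le Ct^{-c-1}\e^{d-1}$. Independence gives $\mathbb E\|K_t\pd S\|_{L^2}^2\le CBt^{-c-1}$. Put $s=B^{-1/(c+1)}$. Since $c\ge2$,
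\[
\mathbb E\int_0^1\ms(K_t\pd S)\,dt\le CBs+CB^{1/2}\int_s^1t^{-\frac{c+1}2}\,dt\le CB^{\frac c{c+1}}.
\]
In the same way $|A_1\Delta|\le C\e^d$ pointwise, and so
\[
\mathbb E\ms\big(A_1(S-T_\e)\big)\le Cq^{1/2}\e^d\le Ck^{1/2}\le CB^{\frac c{c+1}}.
\]

Put $R=\int_0^1K_t\pd S\,dt-A_1(S-T_\e)$. Then $\mathbb E\ms(R)\le CB^{c/(c+1)}$, and
\[
S+R=A_1T_\e-\pd\int_0^1K_tS\,dt
\]
is a cycle homologous to $T$. Apply Lemma \ref{round}, take expectations, and use \eqref{mean}. We obtain
\[
\mina_\Z^g([\Si])\le k+Ck\e^2+C(k/\e)^{\frac c{c+1}}\le k+Ck^{\frac{3c}{3c+2}}.
\]
This proves the theorem.\qed

\section{Proof of Theorem \ref{prod}}
Apply Lemma \ref{rep}, with $c+1$ in place of $c$, to the class of $S^d\times\mathrm{point}$ in $S^d\times S^{c+1}$. Let $X\cong N\times S^c$ be the unit sphere bundle of $E$, with the trivialization pulled back from the $2$-complex in that lemma. We now use $X$ itself as the ambient manifold, with a local product metric $g_0$. The form $\Phi=\pi^*\vol$ is sharp along the set of horizontal planes, since $1-\Phi(\xi)=\frac12|\xi-H|^2$ for unit $\xi$. It calibrates the average $T$ of the leaves.

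We claim that $T$ is homologous to $N\times\mathrm{point}$. Its Poincar\'e dual is the class of the normalized vertical volume form. This class is pulled back from the product of the $2$-complex with $S^c$. So for $c\ge3$ it has no component in $H^c(N,\R)$. For $c=2$ it is half the Euler class of the vertical tangent bundle, which is pulled back from $S^2$. The claim follows in both cases.

Let $d\ge3$, and let $g$ be close to $g_0$. Step 1 of Lemma \ref{persist} applies to the graphs $x\mapsto\exp_yu(x,y)$, with $u$ tangent to $S^c$. The linearization is $-\operatorname{div}\nabla u$, which is invertible by Lemma \ref{lin}(1). We obtain a fibre-preserving diffeomorphism $\Psi$ of $X$ such that the leaves are minimal in $\Psi^*g$. Step 2 is unchanged. Define $\Phi_g$ by requiring that $\Psi^*\Phi_g$ equal the right side of \eqref{onX}. Then $\Psi^*\Phi_g\equiv\tau$ everywhere. By the last paragraph of Step 4, $\Phi_g$ is sharp along $\Psi_*H$.

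For $g=g_0$, and for all nearby $g$ when $d\ge3$, the proof of Lemma \ref{tilt} now applies with $f=c$, $N^\circ=N$, $\chi=1$, $P=\mathrm{id}$ and $\Theta=\pi^*\omega$. An integral cycle $S$ in $k[N\times\mathrm{point}]$ with $\ms(S)\le Ck$ therefore satisfies $\Tilt(S)\ge\ka k^{1-1/c}$. As before, sharpness and the Cauchy--Schwarz inequality give a gap of at least $\ka k^{1-2/c}$.\qed

\begin{thebibliography}{99}
\bibitem{AKT} M. Ajtai, J. Koml\'os and G. Tusn\'ady, \emph{On optimal matchings}, Combinatorica 4 (1984).
\bibitem{AK} L. Ambrosio and B. Kirchheim, \emph{Currents in metric spaces}, Acta Math. 185 (2000).
\bibitem{BS} Y. Benoist and N. de Saxc\'e, \emph{A spectral gap theorem in simple Lie groups}, Invent. Math. 205 (2016).
\bibitem{BG} J. Bourgain and A. Gamburd, \emph{On the spectral gap for finitely-generated subgroups of $SU(2)$}, Invent. Math. 171 (2008).
\bibitem{Bu} D. Burago, \emph{Periodic metrics}, Adv. Soviet Math. 9 (1992).
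\bibitem{CS} F. Cerocchi and A. Sambusetti, \emph{Quantitative bounded distance theorem and Margulis' lemma for $\Z^n$ actions with applications to homology}, arXiv:1412.6516.
\bibitem{CDMW} G. Chambers, D. Dotterrer, F. Manin and S. Weinberger, \emph{Quantitative null-cobordism}, J. Amer. Math. Soc. 31 (2018).
\bibitem{HF} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.
\bibitem{HF2} H. Federer, \emph{Real flat chains, cochains and variational problems}, Indiana Univ. Math. J. 24 (1974).
\bibitem{FF} H. Federer and W. Fleming, \emph{Normal and integral currents}, Ann. of Math. 72 (1960).
\bibitem{Fi} D. Fisher, \emph{First cohomology and local rigidity of group actions}, preprint, 2005.
\bibitem{Ha} R. Hartshorne, \emph{Ample Subvarieties of Algebraic Varieties}, Lecture Notes in Math. 156, Springer, 1970.
\bibitem{HL} R. Harvey and H. B. Lawson, \emph{Calibrated geometries}, Acta Math. 148 (1982).
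\bibitem{HL2} R. Harvey and H. B. Lawson, \emph{Calibrated foliations}, Amer. J. Math. 104 (1982).
\bibitem{Hi} M. Hirsch, \emph{Immersions of manifolds}, Trans. Amer. Math. Soc. 93 (1959).
\bibitem{JS} R. Jerrard and H. M. Soner, \emph{Functions of bounded higher variation}, Indiana Univ. Math. J. 51 (2002).
\bibitem{La} H. B. Lawson, \emph{The stable homology of a flat torus}, Math. Scand. 36 (1975), 49--73.
\bibitem{L1} Z. Liu, \emph{Homologically area-minimizing surfaces that cannot be calibrated}, arXiv:2310.19860.
\bibitem{L2} Z. Liu, \emph{The Hasse principle for geometric variational problems: an illustration via area-minimizing submanifolds}, arXiv:2508.21045.
\bibitem{Ma} R. Ma\~n\'e, \emph{Generic properties and problems of minimizing measures of Lagrangian systems}, Nonlinearity 9 (1996).
\bibitem{Man} F. Manin, \emph{Filling random cycles}, Comment. Math. Helv. 96 (2021).
\bibitem{Mo} J. Moser, \emph{A stability theorem for minimal foliations on a torus}, Ergodic Theory Dynam. Systems 8* (1988).
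\bibitem{Ng} H. Nguyen, \emph{Stability of Diophantine minimal foliations in arbitrary codimension}, arXiv:2610.15984.
\bibitem{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic Groups and Number Theory}, Academic Press, 1994.
\bibitem{Ru} H. Rummler, \emph{Quelques notions simples en g\'eom\'etrie riemannienne et leurs applications aux feuilletages compacts}, Comment. Math. Helv. 54 (1979).
\bibitem{Se} J.-P. Serre, \emph{Groupes d'homotopie et classes de groupes ab\'eliens}, Ann. of Math. 58 (1953).
\bibitem{Sh} Y. Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. 141 (2000).
\bibitem{Su} D. Sullivan, \emph{A homological characterization of foliations consisting of minimal surfaces}, Comment. Math. Helv. 54 (1979).
\bibitem{Zh} Y. Zhang, \emph{On extending calibration pairs}, Adv. Math. 308 (2017); arXiv:1511.03953.
\end{thebibliography}
\end{document}
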